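# Identification of an Anisotropic Nonlinear Elastic Membrane via Dirichlet-to-Neumann Map

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that static displacements and forces, measured on an arbitrary arc of the edge of a taut hyperelastic membrane, determine its prestress and its nonlinear constitutive law on all strains reached by stable flat tests, up to one relabeling of the material points. The law may be inhomogeneous, fully anisotropic and non-analytic. Under uniform tension, data on the whole edge determine an elasticity tensor that is only bounded and measurable. The proofs use the nonlinear coupling between stretching and deflection.

## 1 Introduction

Let $\Omega\subset\mathbf R^2$ be a bounded, simply connected domain with smooth boundary, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$. An equilibrium $y:\overline\Omega\to\mathbf R^3$ of an elastic membrane satisfies

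$$\nabla\cdot C(x,\nabla y)=0\quad\text{in }\Omega, \tag{1.1}$$

the divergence being taken row by row. Frame indifference gives the law the form

$$C(x,q)=q\,S(x,E(q)),\qquad E(q)=\tfrac12(q^Tq-I),\qquad S=\partial_EW,\qquad q\in\mathbf R^{3\times2}. \tag{1.2}$$

Write $\mathrm{Sym}$ for the symmetric $2\times2$ matrices. The stored energy $W(x,E)$ is an arbitrary smooth function of $x\in\overline\Omega$ and of $E\in\mathrm{Sym}$ with $I+2E>0$. For $F\in\mathbf R^{2\times2}$ with $\det F>0$, the Cauchy stress is

$$T(x,F)=(\det F)^{-1}F\,S(x,E(F))\,F^T.$$

A *flat state* is a smooth, orientation preserving embedding $u:\overline\Omega\to\mathbf R^2$ such that $(u,0)$ solves (1.1). We call it *admissible* if the following hold.

* **(A1) Tension.** $S(x,E(\nabla u))$ is positive definite on $\overline\Omega$.
* **(A2) Stability.** The second variation of $\int_\Omega W(x,E(\nabla u))\,dx$ at $u$ is coercive on $H^1_0(\Omega;\mathbf R^2)$.
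* **(A3) Nondegenerate response.** The map $\partial_FT(x,\nabla u(x)):\mathbf R^{2\times2}\to\mathrm{Sym}$ is onto for every $x\in\overline\Omega$.

Given (A1), the other two conditions hold whenever the smallest incremental modulus exceeds the maximal shear stress; see (2.4). For example, $u(x)=x$ is admissible for every $W$ such that $S(x,0)$ is a constant positive multiple of $I$ and $\partial_E^2W(x,0)$ is positive definite.

Let $u$ be admissible and fix $0<\alpha<1$. The linearization of (1.1) at $(u,0)$ splits into an in-plane system and a scalar equation, and both are coercive. Suppose $f\in C_0^\infty(\Gamma;\mathbf R^3)$ is small in $C^{2,\alpha}$. By the Schauder estimates and the implicit function theorem, (1.1) has a unique solution $y^f$ near $(u,0)$ in $C^{2,\alpha}$ with boundary value $(u,0)+f$. It is smooth and depends smoothly on $f$. The Dirichlet-to-Neumann (DN) map near $u$ is

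$$\Lambda_{C,u}(f)=C(x,\nabla y^f)\nu\big|_\Gamma .$$

We want to recover $C$ from this map. There is one obstruction. For an orientation preserving diffeomorphism $\Phi$, set

$$(\Phi_*C)(\Phi(x),q)=(\det\nabla\Phi)^{-1}\,C(x,q\nabla\Phi)\,\nabla\Phi^T .$$

This law again has the form (1.2). It describes the same body with its material points relabeled, and its equilibria are the maps $y\circ\Phi^{-1}$.

**Theorem 1.1** *For $j=1,2$, let $u_j$ be an admissible state for $C_j$, with $u_1=u_2$ on $\Gamma$. Suppose that*

$$\Lambda_{C_1,u_1}(f)=\Lambda_{C_2,u_2}(f)\quad\text{for all small }f\in C_0^\infty(\Gamma;\mathbf R^3). \tag{1.3}$$

*Then $\Phi=u_2^{-1}\circ u_1$ is a diffeomorphism of $\overline\Omega$ equal to the identity on $\Gamma$, and*

$$C_2=\Phi_*C_1 \tag{1.4}$$

*in a neighborhood of the graph of $\nabla(u_2,0)$ in $(\Omega\cup\Gamma)\times\mathbf R^{3\times2}$.*

Thus the data determine the prestress, the six second order moduli, the elasticity tensors of all higher orders, and also the part of the law that its Taylor series does not see. If $\Gamma=\partial\Omega$, the conclusion is also sufficient for (1.3). If both energies are real analytic in $E$, then (1.4) holds for all strains. Without analyticity, the identification continues along large deformations.

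**Theorem 1.2** *Let $u_j^t$, $0\le t\le1$, be admissible states for $C_j$, continuous in $t$ with values in $C^{2,\alpha}$, with $(u_j^t-u_j^0)|_{\partial\Omega}\in C_0^\infty(\Gamma;\mathbf R^2)$. Suppose that each pair $u_1^t,u_2^t$ satisfies the hypotheses of Theorem 1.1. Then $\Phi=(u_2^t)^{-1}\circ u_1^t$ does not depend on $t$. With this one $\Phi$, (1.4) holds near the graph of $\nabla(u_2^t,0)$ over $\Omega\cup\Gamma$, for every $t$.*

Under uniform tension the elasticity tensor needs no regularity. Let $C(x,q)=qS(x,E(q))$ be defined for all $q$, where $S$ is bounded, $\mathrm{Sym}$-valued, measurable in $x$ and continuous in $E$. Assume that for some $c_0,c_1>0$,

$$\begin{aligned}&(C(x,q)-C(x,q')):(q-q')\ge c_0|q-q'|^2,\\ &|S(x,E)-I-A(x)E|\le c_1|E|^2\quad\text{for }|E|\le c_0 .\end{aligned} \tag{1.5}$$

Here $A(x)$ is a bounded, measurable, uniformly positive, symmetric operator on $\mathrm{Sym}$. Every such $A$ occurs: take $W=\operatorname{tr}E+\epsilon(\epsilon^2+AE:E)^{1/2}$ with $\epsilon$ small. By monotonicity, (1.1) has a unique weak solution for every boundary value in $H^{1/2}$. This defines the DN map $\Lambda_C:H^{1/2}(\partial\Omega;\mathbf R^3)\to H^{-1/2}(\partial\Omega;\mathbf R^3)$.

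**Theorem 1.3** *Let $C_1,C_2$ satisfy (1.5) with tensors $A_1,A_2$. If $\Lambda_{C_1}=\Lambda_{C_2}$, then $A_1=A_2$ almost everywhere.*

Kang and Nakamura [12] identified the linear and quadratic terms of a scalar law $C(x,\nabla u)$. They proposed it as a model for finding the second and third order tensors of an elastic body. The scalar theory is now far advanced: see [3, 20], and Lin [13], who treats smooth anisotropic laws following the solution of the anisotropic Calderón problem in [18].

Much less is known for static elasticity. Isotropic linear media are determined in two dimensions [10] and in three [6, 19]. For anisotropic media there are results under structural assumptions such as piecewise homogeneity [4]. For nonlinear media, Nakamura and Sun [16] treat isotropic St. Venant–Kirchhoff materials, and Johansson and Kian [11] treat laws independent of $x$. To our knowledge, the theorems above are the first that identify a general inhomogeneous, anisotropic, nonlinear elastic law from static boundary data. They use deflections out of the plane in an essential way. They do not settle the problem for three-dimensional solids, or for in-plane data alone.

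The idea is that a small deflection solves a conductivity equation whose conductivity is the stress. The theorem of Imanuvilov, Uhlmann and Yamamoto [9] then yields the Cauchy stress of every nearby flat state, as a function on the *deformed* membrane. It does not say which material point carries that stress, so the strain remains unknown. The main step is to recover the motion from the stress fields.

Several ingredients have precedents. Linearization at nontrivial solutions, followed by removal of the resulting diffeomorphism, appears in [2, 13, 20]. For curved membranes of known shape and load, finding the stress without knowing the material is a familiar idea in mechanics [14]. Bal, Monard and Uhlmann [1] recover an anisotropic tensor from interior *displacements*, using solutions with prescribed derivatives.

Section 2 determines the stress. Theorems 1.1 and 1.2 are proved in Section 3, and Theorem 1.3 in Section 4. Section 3 needs the following auxiliary result. The versions we know impose conditions on the characteristic roots (see [17] and the discussion in [15]), so we prove it in the Appendix.

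**Proposition 1.4** *Let $P$ be a $2\times2$ elliptic system of second order with real smooth coefficients on a connected open subset of $\mathbf R^2$. A solution of $Pv=0$ that vanishes on a nonempty open set vanishes identically.*

## 2 Linearization of DN map

For a matrix conductivity $\gamma$, put $\Psi_*\gamma=(\nabla\Psi\,\gamma\,\nabla\Psi^T/|\det\nabla\Psi|)\circ\Psi^{-1}$. We use the following result [9, Theorem 1.2].

*Let $\gamma_1,\gamma_2$ be smooth, symmetric and positive definite on $\overline\Omega$. Suppose that the equations $\nabla\cdot\gamma_j\nabla w=0$ give the same conormal derivative on $\Gamma$ for all Dirichlet data supported in $\Gamma$. Then $\gamma_2=\Psi_*\gamma_1$ for a $C^8$ diffeomorphism $\Psi$ of $\overline\Omega$ equal to the identity on $\Gamma$.*

**Lemma 2.1** *Under the hypotheses of Theorem 1.1, $u_1(\overline\Omega)=u_2(\overline\Omega)$, and the two fields $T_j(\cdot,\nabla u_j)\circ u_j^{-1}$ coincide.*

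*Proof.* Put $\gamma_j=S_j(x,E(\nabla u_j))$. A deflection $\epsilon w$ changes $E$ only by $O(\epsilon^2)$. So the derivative of $y_j^f$ at $f=0$ in the direction $(0,0,h)$ is $(0,0,w)$, where $\nabla\cdot\gamma_j\nabla w=0$ and $w|_{\partial\Omega}=h$. The derivative of the vertical force is $\gamma_j\nabla w\cdot\nu$. By (1.3) and the quoted theorem, $\gamma_2=\Psi_*\gamma_1$.

By (1.2), both components of $u_j$ also solve $\nabla\cdot\gamma_j\nabla w=0$. Hence $u_1$ and $u_2\circ\Psi$ solve the same scalar equation. They have the same Cauchy data on $\Gamma$, by (1.3) with $f=0$. Unique continuation gives $u_1=u_2\circ\Psi$. Therefore $(u_1)_*\gamma_1=(u_2)_*\gamma_2$, which is the assertion. $\square$

We now replace $C_j$ by $(u_j)_*C_j$, and $\Omega,\Gamma$ by their common images. Admissibility and (1.3) are preserved. We may therefore assume

$$u_1=u_2=\mathrm{id},\qquad S_1(x,0)=S_2(x,0)=:\sigma(x),\qquad\nabla\cdot\sigma=0. \tag{2.1}$$

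Put $A_j=\partial_E^2W_j(x,0)$ and $e(v)=\operatorname{sym}\nabla v$. The in-plane linearized operator is

$$P_jv=\nabla\cdot(A_je(v)+\nabla v\,\sigma).$$

It is formally self-adjoint, and strongly elliptic by (A2). The map in (A3) is

$$M_jH=A_j\operatorname{sym}H+H\sigma+\sigma H^T-(\operatorname{tr}H)\sigma. \tag{2.2}$$

If $P_j(\xi)$ denotes the principal symbol, a positive definite symmetric matrix for $\xi\ne0$, then

$$M_j(a\otimes\xi)\,\xi=P_j(\xi)a. \tag{2.3}$$

Let $^\circ$ denote the trace-free part, and let $s_1,s_2$ be the eigenvalues of $\sigma$. For $H\in\mathrm{Sym}$,

$$M_jH:H=A_jH:H+(\operatorname{tr}\sigma)|H^\circ|^2+\operatorname{tr}(H^2\sigma^\circ).$$

So, as claimed in the Introduction, (A2) and (A3) follow from $\sigma>0$ and

$$A_jH:H>\tfrac12|s_1-s_2|\,|H|^2,\qquad 0\ne H\in\mathrm{Sym}. \tag{2.4}$$

Let $B=A_1-A_2$. Let $\mathcal V$ be the space of $v\in C^\infty(\overline\Omega;\mathbf R^2)$ with $P_1v=0$ and $v|_{\partial\Omega}\in C_0^\infty(\Gamma)$. For $v\in\mathcal V$, let $v+X$ be the solution for $P_2$ with the same boundary value. Then $X$ depends linearly on $v$.

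**Lemma 2.2** *For every $v\in\mathcal V$,*

$$M_2\nabla X-(X\cdot\nabla)\sigma=B\,e(v)\quad\text{in }\overline\Omega,\qquad X|_{\partial\Omega}=0. \tag{2.5}$$

*Proof.* Let $f\in C_0^\infty(\Gamma;\mathbf R^2)$ be small. By reflection and local uniqueness, the solutions with data $(f,0)$ have the form $(u_j^f,0)$. The states $u_j^f$ are admissible and again satisfy the hypotheses of Theorem 1.1. By Lemma 2.1, there is one field $\sigma^f$ such that

$$\sigma^f(u_j^f(x))=T_j(x,\nabla u_j^f(x)),\qquad j=1,2. \tag{2.6}$$

Take $f=t\,v|_{\partial\Omega}$ and differentiate at $t=0$. With $v_1=v$ and $v_2=v+X$, we get $\dot\sigma+(v_j\cdot\nabla)\sigma=M_j\nabla v_j$. Subtracting the two equations gives (2.5). $\square$

## 3 Proof of Theorems 1.1 and 1.2

We keep the normalization (2.1). Both theorems will follow from the next statement.

**Proposition 3.1** *$B=0$, and $X=0$ for every $v\in\mathcal V$.*

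The proof compares Taylor expansions in (2.5). For $z\in\overline\Omega$, let $D_zX=M_2(z)\nabla X$. Let $\mathcal H_d(z)$ be the space of homogeneous vector polynomials of degree $d$ annihilated by the principal part of $P_1$ frozen at $z$. Let $\mathcal J_z$ be the space of vector polynomials $p$ of degree at most $3$ with $P_1p=O(|x-z|^2)$.

The coefficient of $\partial_2^2$ in $P_1$ is invertible. So the frozen operator maps homogeneous polynomials of degree $k$ onto those of degree $k-2$. Hence $\dim\mathcal J_z=14$, and the truncations of $\mathcal J_z$ at orders $0,1,2$ have dimensions $2,6,10$. Also, for $d\le3$, every element of $\mathcal H_d(z)$ is the lowest order term at $z$ of an element of $\mathcal J_z$. The next lemma is proved at the end of the section.

**Lemma 3.2** *For $z\in\Omega\cup\Gamma$, the third order Taylor expansion at $z$ maps $\mathcal V$ onto $\mathcal J_z$.*

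We also need two algebraic lemmas. Let $J$ be the rotation by a right angle.

**Lemma 3.3** *For each $z\in\overline\Omega$ the following hold.*

*(1) The kernel of $M_2(z)$ is spanned by an invertible matrix.*

*(2) $D_z$ is injective on homogeneous polynomials of degree at least $2$.*

*(3) There is an automorphism $R_z$ of $\mathrm{Sym}$, locally continuous in $z$, such that $n_z(\xi)=R_z(J\xi\otimes J\xi)$ satisfies $n_z(\xi):M_2(z)(a\otimes\xi)=0$ for all $a,\xi$. In particular $n_z(\partial):D_zX=0$ for all $X$.*

*Proof.* By (A3), the kernel is spanned by one matrix $N$. By (2.3) and ellipticity, $N$ does not have rank one. This proves (1).

Put $G=JN^{-1}$. The surjection $H\mapsto\operatorname{sym}(GH)$ has the same kernel as $M_2(z)$. Hence $D_zX=K\,e(GX)$ for an automorphism $K$ of $\mathrm{Sym}$. Since $e$ annihilates only affine fields, (2) follows. For (3), take $R_z=(K^T)^{-1}$. $\square$

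**Lemma 3.4** *Suppose $B(z)=0$. Let $\beta(x)$ be a homogeneous quadratic polynomial with values in the symmetric operators on $\mathrm{Sym}$. If*

$$n_z(\partial):(\beta\,e(p))=0\quad\text{for all }p\in\mathcal H_d(z),\ d=1,2,3,$$

*then $\beta=0$.*

*Proof.* We drop $z$ from the notation and write $M,P$ for the frozen objects, which are common to both media. By (2.3) and the symmetry of $P(\xi)$,

$$a\cdot P(\xi)b=M(a\otimes\xi):\operatorname{sym}(b\otimes\xi). \tag{3.1}$$

Consider the quartic form $\pi(\xi)=n(\xi):(J\xi\otimes J\xi)$. If $\pi(\xi)=0$ for a real $\xi\ne0$, then $n(\xi)=\operatorname{sym}(b\otimes\xi)$ with $b\ne0$. Then (3.1) gives $P(\xi)b=0$, which is impossible. So $\pi$ is elliptic.

Let $\psi$ be a scalar homogeneous polynomial of degree $d+1$, $1\le d\le3$, with $\pi(\partial)\psi=0$. This equation is Saint-Venant's compatibility condition for the field $n(\partial)\psi$. Thus $n(\partial)\psi=e(p)$, with $p$ homogeneous of degree $d$. By (3.1),

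$$a\cdot Pp=M(a\otimes\partial):n(\partial)\psi=0$$

for every constant vector $a$. So $p\in\mathcal H_d$.

It follows that the formally self-adjoint operator

$$L\psi=n(\partial):(\beta\,n(\partial)\psi)$$

annihilates every polynomial of degree at most $4$ in the kernel of $\pi(\partial)$. Evaluating at each point gives $L=c(x)\pi(\partial)$, where $c$ is a homogeneous quadratic. Comparing the third order terms of $L$ and its adjoint, we find $\nabla c(x)\cdot\nabla\pi(\xi)=0$ for all $\xi$. The choice $\xi=\nabla c(x)$ gives $\pi(\nabla c)=0$. Hence $c=0$, and so $L=0$.

Write $L\psi=\sum\partial_i\partial_j(\tilde\beta\,\nabla^2\psi)_{ij}$, where $\tilde\beta$ is congruent to $\beta$ by a constant automorphism of $\mathrm{Sym}$. The principal symbol of $L$ is zero, so the quadratic form $\tilde\beta H:H$ vanishes on matrices of rank one. It therefore equals $b(x)\det H$ for a homogeneous quadratic $b$. Then $L\psi=\frac12\operatorname{cof}\nabla^2b:\nabla^2\psi$, which forces $\nabla^2b=0$. So $b=0$. $\square$

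The lemma fails for affine $\beta$, because of the Cherkaev–Lurie–Milton invariance of plane stress [5]. The boundary condition in (2.5) removes that freedom.

*Proof of Proposition 3.1.* Let $\mathcal Z$ be the set of points of $\Omega\cup\Gamma$ at which $B$ and $\nabla B$ vanish, and at which $X$ and $\nabla X$ vanish for every $v\in\mathcal V$. It is relatively closed. We show that it contains $\Gamma$ and is relatively open. Below, $X_i$ and $B_i$ denote Taylor terms of degree $i$ at the point under consideration.

*Step 1: $\Gamma\subset\mathcal Z$.* Take a point of $\Gamma$ as the origin, with tangent line $\ell=\{x_2=0\}$. We first note the following fact.

$(*)$ Let $B'$ be a constant operator on $\mathrm{Sym}$. Suppose that for each $p\in\mathcal H_d$, $d=2,3$, there is a homogeneous $Y[p]$ of degree $d$ with $D_0Y[p]=B'e(p)$ and $Y[p]|_\ell=0$. Then $B'=0$.

Indeed, let $p\in\mathcal H_3$. Lemma 3.3 (2) gives $\partial_2Y[p]=Y[\partial_2p]$. So $\nabla Y[p]=0$ on $\ell$, and $B'e(p)=0$ there. The coefficients of $x_1^3$ and $x_1^2x_2$ in $p$ can be chosen freely, so $\nabla p(1,0)$ is arbitrary. This proves $(*)$.

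Now suppose $B=O(|x|^m)$, where $m$ is $0$ or $1$. Given $p\in\mathcal H_d$ with $1\le d\le3$, Lemma 3.2 provides $v\in\mathcal V$ with $v=p+O(|x|^{d+1})$. The first nonzero Taylor term $X_i$, if there is one, vanishes on $\ell$, because $X=0$ on $\Gamma$. If $i<m+d$, then (2.5) gives $D_0X_i=0$, contradicting Lemma 3.3 (1) or (2). Hence $X[p]:=X_{m+d}$ satisfies

$$D_0X[p]=B_m\,e(p),\qquad X[p]|_\ell=0. \tag{3.2}$$

For $m=0$, $(*)$ gives $B(0)=0$. We may then take $m=1$ and write $B_1=x_1B'+x_2B''$. Applying $(*)$ to $\partial_1X[p]-X[\partial_1p]$ gives $B'=0$. Then, on $\ell$, both $M_2(0)\nabla X[p]$ and $\partial_1X[p]$ vanish. By Lemma 3.3 (1), $\nabla X[p]=0$ on $\ell$. So $(*)$ applies to $\partial_2X[p]-X[\partial_2p]$, and $B''=0$.

Finally, for any $v\in\mathcal V$ we have $X(0)=0$, $\partial_1X(0)=0$ and $M_2(0)\nabla X(0)=0$. Thus $\nabla X(0)=0$.

*Step 2: $\mathcal Z$ is open.* Let $z_0\in\mathcal Z$. By Lemma 3.2, choose a $14$-dimensional space $V\subset\mathcal V$ that is mapped onto $\mathcal J_{z_0}$. It is mapped onto $\mathcal J_z$ for all $z\in\overline\Omega$ near $z_0$. Therefore the spaces

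$$V_d(z)=\{v\in V:\ v=O(|x-z|^d)\},\qquad d=1,2,3,$$

have constant dimensions, and have bases depending continuously on $z$. Let $X^1,\dots,X^{14}$ correspond to a fixed basis of $V$, and put

$$Z=(B,\nabla B,X^1,\nabla X^1,\dots,X^{14},\nabla X^{14}).$$

Let $v$ be one of the basis vectors of $V_d(z)$, and let $p$ be its Taylor term of degree $d$ at $z$. The estimates below concern polynomial coefficients and are uniform in $z$.

The Taylor terms of $B\,e(v)$ of degree at most $d$ involve only $B_0$ and $B_1$, so they are $O(|Z(z)|)$. The term of degree $d+1$ is $B_2e(p)+O(|Z(z)|)$. The term of degree $i-1$ on the left of (2.5) is

$$D_zX_i+O(|X_0|+\dots+|X_{i-1}|).$$

We have $X_0,X_1=O(|Z(z)|)$. Lemma 3.3 (2) and induction then give $X_i=O(|Z(z)|)$ for $i\le d+1$. In the next degree we obtain

$$D_zX_{d+2}=B_2e(p)+O(|Z(z)|).$$

Applying $n_z(\partial)$ eliminates $X_{d+2}$:

$$n_z(\partial):(B_2e(p))=O(|Z(z)|). \tag{3.3}$$

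As $v$ runs through the three bases, the left sides of (3.3) define a linear map of $B_2$ that depends continuously on $z$. At $z_0$ the polynomials $p$ span the spaces $\mathcal H_d(z_0)$, so this map is injective by Lemma 3.4. Hence $|\nabla^2B|\le c|Z|$ near $z_0$.

The terms of degree one in (2.5) and Lemma 3.3 (2) also give, for every $v\in\mathcal V$,

$$|\nabla^2X|\le c_v(|X|+|\nabla X|+|B|+|\nabla B|). \tag{3.4}$$

Thus $|\nabla Z|\le c|Z|$ in a connected relative neighborhood $U$ of $z_0$. Since $Z(z_0)=0$, Gronwall's inequality along curves gives $Z=0$ in $U$. Then (3.4) gives $X=0$ in $U$ for every $v\in\mathcal V$. So $U\subset\mathcal Z$.

By connectedness, $\mathcal Z=\Omega\cup\Gamma$. $\square$

*Proof of Theorem 1.1.* Let $f\in C_0^\infty(\Gamma;\mathbf R^2)$ be small. For each $t\in[0,1]$, apply Section 2 and Proposition 3.1 with $u_1^{tf},u_2^{tf}$ as the reference states. The conclusion $X=0$ says that the two velocity fields on the deformed domain coincide:

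$$(\partial_tu_1^{tf})\circ(u_1^{tf})^{-1}=(\partial_tu_2^{tf})\circ(u_2^{tf})^{-1}.$$

This common field is Lipschitz, uniformly in $t$. So $u_1^{tf}(x)$ and $u_2^{tf}(x)$ solve the same ordinary differential equation, and by (2.1) both start at $x$. Hence

$$u_1^f=u_2^f. \tag{3.5}$$

By (2.6), $S_1$ and $S_2$ agree at $(x,E(\nabla u_1^f(x)))$ for all $x$ and all small $f$.

Fix $z\in\Omega\cup\Gamma$. By Lemma 3.2, there are $v^1,\dots,v^4\in\mathcal V$ whose gradients at $z$ span $\mathbf R^{2\times2}$. Take $f=\sum s_kv^k|_{\partial\Omega}$ and apply the inverse function theorem in $s$, with $x$ as a parameter. The points $(x,\nabla u_1^f(x))$ fill a relative neighborhood of $(z,I)$. Since $F\mapsto E(F)$ is a submersion at $I$, we get $S_1=S_2$ near $(z,0)$. Undoing the normalization (2.1) gives (1.4). $\square$

*Proof of Theorem 1.2.* In the original variables, (3.5) reads $u_1^f=u_2^f\circ\Phi$. Apply this with $u_j^t$ as the reference states. For $s$ near $t$, local uniqueness identifies $u_j^s$ with the solution for the data $(u_j^s-u_j^t)|_{\partial\Omega}$, and these data do not depend on $j$. So $(u_2^t)^{-1}\circ u_1^t$ is locally constant in $t$, hence constant. Theorem 1.1 gives the rest. $\square$

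*Proof of Lemma 3.2.* We use the duality argument of Lax and Malgrange. First let $z\in\Omega$. Let $\lambda$ be a vector distribution of order at most $3$, supported at $z$, that annihilates $\mathcal V$. Solve $P_1w=\lambda$ with $w|_{\partial\Omega}=0$. Then $w$ is smooth on $\overline\Omega\setminus\{z\}$, and Green's formula shows that its conormal derivative vanishes on $\Gamma$.

Extend the coefficients smoothly across a small arc of $\Gamma$, and extend $w$ by zero. The extension is still a solution there, so Proposition 1.4 shows that $w$ is supported at $z$. By ellipticity, $P_1$ raises the order of such a distribution by exactly $2$. So $w$ has order at most $1$, and $\lambda(p)=w(P_1p)=0$ for $p\in\mathcal J_z$. This proves surjectivity.

If $z\in\Gamma$, push the boundary slightly outward near $z$ by a diffeomorphism that is $C^1$-close to the identity. This gives a domain $\Omega'\supset\Omega\cup\{z\}$ on which the extended operator is still coercive. Apply the interior case to $\Omega'$, with data supported in $\partial\Omega'\setminus\overline\Omega$. The restrictions of these solutions belong to $\mathcal V$. $\square$

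## 4 Proof of Theorem 1.3

Unique continuation is not available here. We use instead the term of the DN map that is cubic in the deflection.

Let $g$ be a polynomial vector field and $h$ a real harmonic polynomial. Put $m=\frac12\nabla h\otimes\nabla h$, and let $v\in g+H_0^1(\Omega;\mathbf R^2)$ solve

$$\nabla\cdot(\nabla v+\Sigma)=0,\qquad\Sigma=A(e(v)+m). \tag{4.3}$$

Consider any family $y_\epsilon=(x+\epsilon^2v_\epsilon,\ \epsilon h+\epsilon^2w_\epsilon)$ with $v_\epsilon\to v$ and $w_\epsilon\to0$ in $H^1$. Put $S_\epsilon=S(x,E(\nabla y_\epsilon))$. By (1.5), $\epsilon^{-2}(S_\epsilon-I)\to\Sigma$ in measure. Since $|S-I|\le c\min(1,|E|)$, we also have

$$\epsilon^{-2}|S_\epsilon-I|\le c\,(1+|\nabla v_\epsilon|+|\nabla w_\epsilon|).$$

So the convergence holds in $L^2$. As $S_\epsilon$ is bounded, it follows that

$$C(x,\nabla y_\epsilon)=\begin{pmatrix}I+\epsilon^2(\nabla v+\Sigma)\\ \epsilon\nabla h^T\end{pmatrix}+o(\epsilon^2)\quad\text{in }L^2. \tag{4.4}$$

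The displayed matrix is divergence free. Take first $v_\epsilon=v$ and $w_\epsilon=0$. Then (4.4) and strong monotonicity show that the exact solution with boundary value $(x+\epsilon^2g,\epsilon h)$ differs from $(x+\epsilon^2v,\epsilon h)$ by $o(\epsilon^2)$ in $H^1$. So the exact solutions also form a family of the above kind, which we now call $y_\epsilon$.

Pair the boundary force of $y_\epsilon$ with $(g,0)$. By (4.3) and (4.4), the coefficient of $\epsilon^2$ is $\int|\nabla v|^2+\Sigma:e(v)$. Next pair it with $(0,0,h)$. Since $h$ is harmonic, the result is

$$\epsilon\int|\nabla h|^2+\int(S_\epsilon-I)\nabla y_\epsilon^3\cdot\nabla h=\epsilon\int|\nabla h|^2+2\epsilon^3\int\Sigma:m+o(\epsilon^3).$$

Therefore $\Lambda_C$ determines

$$\min_{v\in g+H_0^1}\int_\Omega|\nabla v|^2+A(e(v)+m):(e(v)+m)\,dx. \tag{4.5}$$

We have $|\nabla v|^2=2|e(v)^\circ|^2+2\det\nabla v$ and $\nabla\cdot m^\circ=0$. Thus $\int\det\nabla v$ and $\int e(v):m^\circ$ depend only on $g$ and $h$. Up to known terms, (4.5) is therefore $Q(e(g)+m)$, where

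$$Q(k)=\min_{\varphi\in H_0^1}\int_\Omega K(k+e(\varphi)):(k+e(\varphi))\,dx,\qquad Kk=Ak+2k^\circ .$$

This is a bounded quadratic form on $L^2(\Omega;\mathrm{Sym})$.

The field $m^\circ$ is trace free and divergence free. So it satisfies Saint-Venant's condition and can be absorbed into $e(g)$. Also $m-m^\circ=|\partial_\zeta h|^2I$, where $\zeta=x_1+ix_2$, and $\partial_\zeta h$ is an arbitrary holomorphic polynomial. Let $\mathcal D$ be the symmetric bilinear form of $Q_1-Q_2$. We have shown that

$$\mathcal D(k,k)=0\quad\text{for }k=e(g)+|\phi|^2I \tag{4.6}$$

for all polynomial fields $g$ and all holomorphic polynomials $\phi$.

The functions $|\phi|^2$ span the real polynomials. Scaling $g$ in (4.6) therefore gives $\mathcal D(e(g),e(g'))=0$, and $\mathcal D(e(g),fI)=0$ for all $f\in L^2$. It remains to treat $d(f,f')=\mathcal D(fI,f'I)$, which we extend complex bilinearly. Polarizing $d(|\phi|^2,|\phi|^2)=0$ gives

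$$d(\phi_1\bar\theta_1,\phi_2\bar\theta_2)+d(\phi_1\bar\theta_2,\phi_2\bar\theta_1)=0 \tag{4.7}$$

for holomorphic polynomials, and by continuity for entire functions.

Fix $\xi\in\mathbf R^2$. For $a,b\in\mathbf C$, put

$$\Psi(a,b)=d\big(e^{i\xi\cdot x+a\zeta+b\bar\zeta},\ e^{i\xi\cdot x-a\zeta-b\bar\zeta}\big).$$

This is an entire function of exponential type, and (4.7) gives $\Psi(a,-b)=-\Psi(a,b)$. It is bounded on the set $b=-\bar a$, where both arguments of $d$ have modulus one. By oddness it is also bounded on $b=\bar a$.

Hence $t\mapsto\Psi(ta,-t\bar a)$ is bounded on the real and imaginary axes. By the Phragmén–Lindelöf principle in each quadrant and Liouville's theorem, it equals $\Psi(0,0)=0$. Thus $d(e^{i(\xi+\eta)\cdot x},e^{i(\xi-\eta)\cdot x})=0$ for all $\xi,\eta\in\mathbf R^2$, and $d=0$.

Every $\mathrm{Sym}$-valued polynomial has the form $e(g)+fI$, because $g\mapsto e(g)^\circ$ is the Cauchy–Riemann operator. We conclude that $Q_1=Q_2$.

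For a smooth divergence free field $\tau$ with values in $\mathrm{Sym}$,

$$\sup_k\Big(2\int\tau:k-Q(k)\Big)=\int K^{-1}\tau:\tau .$$

Take $\tau=\operatorname{cof}\nabla^2\psi$ and polarize. With $G=K_1^{-1}-K_2^{-1}$, we obtain

$$\int_\Omega G\operatorname{cof}\nabla^2\psi:\operatorname{cof}\nabla^2\psi'\,dx=0,\qquad\psi,\psi'\in C^\infty(\overline\Omega).$$

Choose $\psi=\chi e^{it\xi\cdot x}$ and $\psi'=e^{-it\xi\cdot x}$ with $\chi\in C_0^\infty(\Omega)$, divide by $t^4$, and let $t\to\infty$. For almost every $x$, the form $G(x)H:H$ then vanishes on matrices of rank one. So it equals $b(x)\det H$ with $b\in L^\infty$. The choice $\psi'=|x|^2$ now gives $\int b\,\Delta\psi=0$ for all $\psi\in C^\infty(\overline\Omega)$, and so $b=0$. Hence $K_1=K_2$ and $A_1=A_2$. $\square$

## 5 Appendix – Proof of Proposition 1.4

We follow Hörmander's localization method [7]. The weight receives extra convexity where two characteristic roots meet.

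*Reduction.* Let $p(x,\xi)$ be the determinant of the principal symbol. We may assume that it is positive. Applying the adjugate of the principal part to $Pv=0$ gives, locally,

$$|p(x,\partial)v|\le c\sum_{k\le3}|\nabla^kv|. \tag{5.1}$$

If the proposition fails, some open disc on which $v=0$ touches $\operatorname{supp}v$ at an interior point of the domain. Take this point as the origin. If $p(0,\cdot)$ has simple roots, Calderón's uniqueness theorem gives a contradiction; its Carleman estimate [8, §28.1] applies to each component of $v$.

Otherwise, after a linear change of variables, $p(0,\xi)=|\xi|^4$. Every quartic is uniquely the sum of a harmonic quartic and a multiple of $|\xi|^2$. So the inverse function theorem gives, near $x=0$, a smooth decomposition $p=g^2+h$. Here $g$ is a positive quadratic form in $\xi$, the quartic $h$ is trace free with respect to $g$, and $h(0,\cdot)=0$.

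Pass to isothermal coordinates for $g$, and write $\partial,\bar\partial$ for the complex derivatives. After division by a positive function, (5.1) holds with

$$p=(1+|a|^2)\partial^2\bar\partial^2-a\,\partial^4-\bar a\,\bar\partial^4,$$

where $a(x)$ is smooth and $a(0)=0$. Let $\eta>0$ be small. After a rotation and a dilation, we may assume that in the unit disc

$$\|a\|_{C^3}\le\eta,\qquad\operatorname{supp}v\subset\{x_1\le\eta x_2^2\},$$

and that $c\le1$ in (5.1). We shall choose first $M$ large, then $\eta$ small, then $\tau$ large. Constants implied by $\lesssim$ are independent of all three.

*Local scales.* Put

$$\rho=|a|^{1/2}+(|\nabla a|/\tau)^{1/3}+\tau^{-1/2},\qquad V=1+\frac{|\nabla a|}{\rho},\qquad\delta=(\tau V)^{-1/2},\qquad\kappa=(V/\tau)^{1/2}.$$

From $|\nabla a|/\tau\le\min(\rho^3,\rho\kappa^2)$ we get

$$\delta\le\tau^{-1/2}\le\kappa\lesssim\rho\lesssim|a|^{1/2}+\kappa. \tag{5.2}$$

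Let $U_z$ be the disc with center $z$ and radius $c_0\delta(z)$. On $U_z$, the gradient $\nabla a$ varies by $O(c_0\tau^{-1/2})$. Since $|\nabla a|\delta\le\rho\kappa$ and $\delta^2\le\rho\kappa$, we also have

$$|a-a(z)|\lesssim c_0\,\rho(z)\kappa(z)\quad\text{on }U_z. \tag{5.3}$$

So for a small absolute constant $c_0$, the functions $\rho,V,\delta,\kappa$ are comparable on $U_z$ to their values at $z$.

*The weight.* Fix a smooth convex function $\omega$ on $(0,\infty)$ that equals $s^{3/2}$ for $s\le1$ and is affine for $s\ge2$. Put

$$A=(|a|^2+\tau^{-2})^{1/2},\qquad R=|\nabla a|^2+\tau^{-1},\qquad s=A/R,\qquad\psi=R\,\omega(s).$$

The functions $\omega'\ge0$ and $\omega-s\omega'$ are bounded. Hence $0\le\psi\lesssim A$ and $|\nabla\psi|\lesssim\eta$. Differentiating twice gives $\nabla^2\psi=H+O(1)$, where

$$H=\frac{\omega'}{A}\big(\operatorname{Re}\nabla a\otimes\nabla\bar a-\nabla A\otimes\nabla A\big)+\frac{\omega''}{R}(\nabla A-s\nabla R)^{\otimes2}\ \ge\ 0 .$$

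We have $|\nabla R|^2\lesssim R$ and $AR\ge\tau^{-2}$. For $s\le1$ this gives

$$\operatorname{tr}H=\frac{\frac32(|\nabla a|^2-|\nabla A|^2)+\frac34|\nabla A-s\nabla R|^2}{(AR)^{1/2}}\ \ge\ \tfrac38s^{-1/2}-O(1).$$

The final lower bound is trivial for $s\ge1$. Since $s^{-1/2}\ge|\nabla a|/\rho$, it follows that $V\lesssim1+\operatorname{tr}H$.

Let $K$ be a large absolute multiple of $M$, let $r=1/(8K)$, and set

$$\phi=x_1+Kx_1^2-x_2^2+M\psi .$$

For small $\eta$ we have $\partial_1\phi\ge1/4$ and $|\nabla\phi|\le3$ on $|x|\le2r$. Let $L$ be $\bar\partial+\beta\partial$ or its conjugate, with $\beta$ constant and $|\beta|\le1/2$. The term $Kx_1^2$ absorbs the $O(M)$ part of the Hessian, so $L\bar L\phi\gtrsim MV$.

*The local estimate.* Write $\|f\|=\|e^{\tau\phi}f\|_{L^2}$. Fix $z$, evaluate $\rho,\delta,\kappa$ at $z$, and let $f\in C_0^\infty(U_z\cap\{|x|<r\})$. Integration by parts gives

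$$\|Lf\|^2\ge2\tau\int(L\bar L\phi)\,e^{2\tau\phi}|f|^2\ \gtrsim\ \mu^2\|f\|^2,\qquad\mu=\sqrt M/\delta=\sqrt M\,\tau\kappa. \tag{5.4}$$

With $\beta^2=a(z)$, the frozen operator is

$$p_z=(\bar\partial-\beta\partial)(\bar\partial+\beta\partial)(\partial-\bar\beta\bar\partial)(\partial+\bar\beta\bar\partial).$$

Let $p^{(\gamma)}$ denote derivatives of the symbol in $\xi$. The operators $p_z^{(\gamma)}$, $\nabla^2$ and $\beta\nabla^3$ are combinations, with bounded coefficients, of products of $4-|\gamma|$, two and three of these four factors, respectively. Iterating (5.4) gives

$$\mu^{|\gamma|}\|p_z^{(\gamma)}f\|+\mu^2\|\nabla^2f\|+|\beta|\mu\|\nabla^3f\|\lesssim\|p_zf\|. \tag{5.5}$$

Put $N(f)=\sum_{k\le4}\tau^{4-k}\|\nabla^kf\|$. Since $\partial_1\phi\ge1/4$, integration by parts gives $\tau\|\nabla^kf\|\lesssim\|\nabla^{k+1}f\|$. The weight is comparable to a constant on discs of radius $1/\tau$. The interior elliptic estimate and interpolation on such discs therefore yield

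$$N(f)\lesssim\|p_zf\|+\min\big(\tau\|\nabla^3f\|,\ \tau^2\|\nabla^2f\|\big).$$

We may assume $\sqrt M\rho\kappa\le1$ and $\kappa\le1$. Then (5.2) and (5.5) give

$$\sqrt M\,\rho\kappa\,N(f)\lesssim\|p_zf\|. \tag{5.6}$$

By (5.3), $\delta^{-|\gamma|}\|(p^{(\gamma)}-p_z^{(\gamma)})f\|\lesssim\rho\kappa N(f)$ for every $\gamma$, including $\gamma=0$. For large $M$, (5.6) absorbs these errors. Since $\rho\kappa\ge1/\tau$, we arrive at

$$\mathcal E(f):=\sum_{\gamma\ne0}\|\delta^{-|\gamma|}p^{(\gamma)}f\|^2+\sum_{k\le3}\|\nabla^kf\|^2\ \lesssim\ M^{-1}\|pf\|^2. \tag{5.7}$$

Here $\delta$ may again be regarded as a function of $x$.

*Conclusion.* Because $\delta$ is slowly varying, there is a partition of unity $\chi_j$ subordinate to discs $U_{z_j}$ of bounded overlap, with $|\partial^\gamma\chi_j|\lesssim\delta^{-|\gamma|}$ [8, §1.4]. For any $f\in C_0^\infty(\{|x|<r\})$, Leibniz's formula gives

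$$\mathcal E(f)\lesssim\sum_j\mathcal E(\chi_jf)\lesssim M^{-1}\sum_j\|p(\chi_jf)\|^2\lesssim M^{-1}\big(\|pf\|^2+\mathcal E(f)\big).$$

So for large $M$, (5.7) holds for all such $f$.

Apply it to $\chi v$, where $\chi\in C_0^\infty(\{|x|<r\})$ equals $1$ for $|x|\le r/2$. For large $M$ the right side of (5.1) is absorbed. The remaining terms are supported in $\operatorname{supp}v\cap\{r/2\le|x|\le r\}$. On that set, for small $\eta$ and large $\tau$,

$$\phi\le-\tfrac12|x|^2+M\psi\le-r^2/16 .$$

On the other hand, $\phi\ge-r^2/32$ on a neighborhood of $0$ independent of $\tau$. Letting $\tau\to\infty$ gives $v=0$ near $0$, which contradicts $0\in\operatorname{supp}v$. $\square$
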